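\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\iso}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Int}{Int}

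\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Bounded analytic distributions are measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/\Q_p$ be a finite extension and $K$ a complete field between $L$ and $\mathbb{C}_p$. The $K$-valued locally $L$-analytic distributions on $\OO_L$ are the functions on a rigid curve $\X$, the character variety of Schneider and Teitelbaum. We prove that every bounded function on $\X$ is a measure, provided $K$ is not perfectoid. For $L\neq\Q_p$ this condition on $K$ is also necessary. This answers an open question in $p$-adic Fourier theory, studied by Ardakov--Berger and by Berger--Sprang. We also prove a Hartogs theorem for $\X$: if $L\neq\Q_p$, the bounded Robba ring of $\X$ is just the Iwasawa algebra.

As applications, we determine the image of the Iwasawa algebra under base change to the overconvergent distribution algebra of a saturated group, and we show that the Lubin--Tate coefficient polynomials span all integer-valued polynomials on $\OO_L$.
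\end{abstract}

\maketitle

\section{Introduction}

A compact $p$-adic Lie group $G$ gives rise to several convolution algebras, each governing its own class of representations. The smallest is the Iwasawa algebra of measures. It lies in the locally analytic distribution algebra $D(G,K)$ of \cite{ST02,ST03}. For saturated $G$, the latter lies in the overconvergent algebra $D^\dagger(G,K)$ of Lahiri, Sorensen and Strauch \cite{LSS26}. Over $\Q_p$ the measures are easy to recognize: they are the distributions whose Mahler coefficients are bounded.

Now let $G$ be a group over a finite extension $L/\Q_p$. A measure is still determined by its values on $L$-analytic functions, but these functions have only one derivative where there used to be $[L:\Q_p]$. Restriction to $L$-analytic functions underlies Clozel's base change \cite{Clo17}, which \cite{LSS26} proposes to study with overconvergent distributions. The purpose of this article is to decide which $L$-analytic distributions come from measures.

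The essential case is $G=\OO_L$. Let $K\subset\mathbb{C}_p$ be a complete field containing $L$. In \cite{ST01} Schneider and Teitelbaum construct a rigid curve $\X$ over $K$ whose points are the locally $L$-analytic characters of $\OO_L$. They identify the algebra of locally $L$-analytic distributions with $\OO(\X)$. Over $\mathbb{C}_p$ the curve $\X$ becomes an open disc, but over a finite extension of $L$ it is not a disc unless $L=\Q_p$. Write $\OO^+(\X)$ for the ring of functions bounded by $1$. A measure $\mu$ has the Fourier transform $\hat\mu(\chi)=\int\chi\,d\mu$, and this defines an injection
\begin{equation}\label{fourier}
\OO_K[\![\OO_L]\!]\longrightarrow\OO^+(\X).
\end{equation}
The question is whether (\ref{fourier}) is onto. Our first main result gives the answer for all $L$ and $K$.

\begin{thm}\label{mainone}
\leavevmode
\begin{itemize}
\item[(1)] If $K$ is not perfectoid, for instance if $K/\Q_p$ is finite, then (\ref{fourier}) is an isomorphism.
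\item[(2)] If $K$ is perfectoid and $L\neq\Q_p$, then (\ref{fourier}) is not surjective, even after inverting $p$.
\end{itemize}
\end{thm}

For $K=L$, the bounded functions on the \emph{curve} $\X$ thus form a regular local ring of dimension $[L:\Q_p]+1$. Equivalently, every bounded function on $\X$ extends uniquely to a bounded function on the polydisc of all continuous characters. We prove part (1) for character varieties of any dimension; see Theorem \ref{general}.

The ring $\OO^+(\X)$ was studied by Berger, Schneider and Xie \cite{BSX20}. The surjectivity of (\ref{fourier}) for $K=L$ is the subject of the paper \cite{AB23} of Ardakov and Berger. They give several reformulations, one of which is that $\OO^+(\X)$ should be stable under a normalized trace operator $\psi$. We follow them in approaching the problem through $\psi$. For $L=\Q_{p^2}$, Berger and Sprang \cite{BS25} turned the question into one about integer-valued polynomials and found numerical evidence for a positive answer. To our knowledge, part (1) was not known for any $L\neq\Q_p$.

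The aim of \cite{BSX20} is a theory of $(\varphi,\Gamma)$-modules over $\X$ that could serve for $\GL_2(L)$ as Fontaine's theory serves for $\GL_2(\Q_p)$. The natural integral structure for such a theory is the bounded Robba ring $\EE^\dagger_K(\X)$, which consists of the bounded functions defined near the boundary of $\X$. For $L=\Q_p$ it contains many Laurent series with poles. Our second main result says that for all other $L$ there are none.

\begin{thm}\label{maintwo}
Suppose $L\neq\Q_p$ and $K$ is not perfectoid. Then every bounded function defined near the boundary of $\X$ extends to all of $\X$. Hence
$$
\EE_K^\dagger(\X)=\OO_K[\![\OO_L]\!][1/p].
$$
\end{thm}

It follows that all \'etale $(\varphi,\Gamma)$-modules over the unit ball of $\EE^\dagger_K(\X)$ are constant when $K/L$ is finite (Corollary \ref{phigamma}). So Fontaine's equivalence has no analogue over this ring.

Here is the idea behind both theorems. Let $\zeta$ be a character of order $p$, and consider the average
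$$
g(\chi)=\frac1p\sum_{j=0}^{p-1}f(\chi\zeta^j)
$$
of a bounded function $f$. We have to show that division by $p$ does not increase the norm. If $\chi^{p^n}=\zeta$, the points $\chi\zeta^j$ form a Galois orbit. Then $g(\chi)$ is a normalized trace in the cyclotomic tower, and Tate's estimates bound it. These characters $\chi$ form a discrete set, but we show that they detect the norm of \emph{every} bounded function (Proposition \ref{sampling}). Indeed, a function that is too small at all of them has so many zeros that its Blaschke sum dominates the harmonic series.

In Section \ref{appl} we solve the moment problem on $\OO_L^r$ and apply it to base change for an arbitrary saturated group. We also prove the statement about integer-valued polynomials that was tested numerically in \cite{AB23,BS25}.

For non-commutative $G$ our criterion depends on a chart. We do not know whether the Iwasawa algebra can also be characterized ring-theoretically inside the $L$-analytic distribution algebra of a saturated group, for example by power-boundedness.

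\section{Notation}

We write $C=\mathbb{C}_p$, with valuation $v$ normalized by $v(p)=1$ and absolute value $|x|=p^{-v(x)}$. Throughout, $K$ is the closure in $C$ of an algebraic extension $k$ of $\Q_p$. The group $G_K=\Gal(\overline{\Q}_p/k)$ acts on $C$, with fixed field $K$ by the Ax--Sen--Tate theorem. We put $K_n=K(\mu_{p^n})$.

Let $G^w$, for $w\geq-1$, be the upper ramification subgroups of $\Gal(\overline{\Q}_p/\Q_p)$. We say $K$ has \emph{finite conductor} if $k$ is fixed by some $G^w$. By \cite[Sect.~2]{CG96} and \cite[Prop.~6.6.6]{GR03}, this holds if and only if $K$ is not perfectoid. If $K$ has finite conductor, so does every $K_n$.

For a profinite group $T$, the ring $\OO_K[\![T]\!]$ consists of the finitely additive $\OO_K$-valued functions on the compact open subsets of $T$. The Dirac measure at $a$ is $\delta_a$. If $T=\Z_p^d$ with standard basis $(e_i)$, this is the power series ring over $\OO_K$ in the elements $\delta_{e_i}-1$. The norm of a measure is then its Gauss norm, which is multiplicative.

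\section{Character varieties}

\subsection{Subgroups of the character polydisc}

Let $T$ be a free $\Z_p$-module of rank $d\geq1$. Let $\widehat T$ be the rigid group whose $C$-points are the continuous characters $\chi:T\to1+\mm_C$. It is an open polydisc of dimension $d$. The homomorphism $\chi\mapsto\log\circ\chi$ from $\widehat T$ to the vector group $\Hom(T,\mathbb{G}_a)$ is \'etale, and its kernel consists of the torsion characters.

\begin{defn}
For a $K$-subspace $W\subset\Hom_{\Z_p}(T,K)$, let $\X_W\subset\widehat T_K$ be the inverse image of $W$ under $\log$. We call $W$ \emph{separating} if $0$ is the only element of $T$ killed by every $w\in W$.
\end{defn}

These groups appear in \cite{Far19}. The corresponding Fourier theory is developed in \cite{KS25,GHH25}, but we will not need it.

The group $\X_W$ is smooth of dimension $\dim W$, and it contains all torsion characters. The $p$-th power map $[p]$ is a finite \'etale covering of $\X_{W,C}$ by itself, with Galois group $\widehat T[p]$. By the Ax--Sen--Tate theorem, $\OO(\X_W)$ is the ring of $G_K$-invariants in $\OO(\X_{W,C})$. Invariance of $f$ means that $f(\sigma\chi)=\sigma f(\chi)$, where $\sigma\chi=\sigma\circ\chi$. We let $\OO^+(\X_W)$ be the subring of functions bounded by $1$.

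A measure $\mu\in\OO_K[\![T]\!]$ defines $\hat\mu\in\OO^+(\X_W)$. Finite Fourier inversion gives
\begin{equation}\label{inversion}
\mu(a+p^nT)=p^{-nd}\sum_{\chi\in\widehat T[p^n]}\chi(a)^{-1}\hat\mu(\chi),
\end{equation}
so the map $\mu\mapsto\hat\mu$ is injective.

\begin{exmp}\label{LT}
Let $T=\OO_L$ with $L\subset K$, and let $W$ be spanned by the inclusion $\OO_L\subset K$. Then $\X_W$ is the curve $\X$ of the introduction. Let $\FF$ be a Lubin--Tate formal group for $L$, with coordinate $Z$ and logarithm $\log_\FF$. By \cite[Sect.~3]{ST01} there is a period $\Omega\in\OO_C$ with the following properties.
\begin{itemize}
\item[(a)] The series $\Theta(Z)=\exp(\Omega\log_\FF Z)$ lies in $1+Z\OO_C[\![Z]\!]$.
\item[(b)] Sending $z$ to the character $a\mapsto\Theta([a](z))$ is an isomorphism from the generic fibre of $\FF$ over $C$ onto $\X_C$.
\item[(c)] $v(\Omega)=\frac1{p-1}-\frac1{e(q-1)}$, where $e$ is the ramification index and $q$ is the cardinality of the residue field of $L$.
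\end{itemize}
In particular $|\Omega|<1$ unless $L=\Q_p$.

The function $t(\chi)=\log\chi(1)$ is defined over $K$, and $t=\Omega\log_\FF Z$. It is a local parameter at the identity. So $G_K$ acts on $\OO_C[\![Z]\!]\subset C[\![t]\!]$ through the coefficients of the powers of $t$, and
\begin{equation}\label{intersection}
\OO^+(\X)=\OO_C[\![Z]\!]\cap K[\![t]\!].
\end{equation}
\end{exmp}

\begin{lem}\label{identity}
A function on $\X_{W,C}$ which vanishes near every torsion point is zero.
\end{lem}

\begin{proof}
Let $B\subset\X_{W,C}$ be a small closed polydisc around the identity. The sets $[p^n]^{-1}(B)$ cover $\X_{W,C}$, and each is finite \'etale over $B$. Every connected component of $[p^n]^{-1}(B)$ therefore surjects onto $B$, and so contains a torsion point. The components are smooth, hence the identity principle applies.
\end{proof}

\subsection{Uniformization of curves}\label{curves}

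Suppose $W$ is a separating \emph{line}. Then $\X_{W,C}$ is isomorphic, as a rigid group, to the generic fibre of a one-dimensional formal group $\FF$ of height $d$ over $\OO_C$. For $\X$ this is Example \ref{LT}.

In general we use \cite[Thm.~5.2.1]{SW13}. It says that $p$-divisible groups over $\OO_C$ are equivalent to pairs $(T',W')$, where $T'$ is a finite free $\Z_p$-module and $W'\subset T'\otimes C(-1)$ is a subspace. The height is the rank of $T'$, and the dimension is $\dim W'$. The generic fibre is the inverse image of $W'$ under the logarithm of $T'(-1)\otimes\widehat{\mathbb{G}}_m$; see \cite[Sect.~5.2]{SW13} and \cite{Far19}. We take $T'=\Hom(T,\Z_p(1))$ and $W'=W\otimes_KC$. A quotient $\Q_p/\Z_p$ of the resulting group would give a nonzero element of $T$ killed by $W$. Hence the group is connected, as claimed.

We fix a coordinate $Z$ on $\FF$ and identify $\X_{W,C}$ with the open unit disc. Put $Q=p^d$. Then $[p](Z)=\sum_{i\geq1}c_iZ^i$, with $c_1=p$, $|c_Q|=1$ and $|c_i|<1$ for $i<Q$. Choose a rational number $s^*>0$ such that $v(c_i)>(Q-i)s^*$ for all $i<Q$. Then
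\begin{equation}\label{newton}
v([p]x)=Qv(x)\quad\text{if }v(x)\leq s^*,\qquad\qquad v([p]x)>Qs^*\quad\text{if }v(x)>s^*.
\end{equation}
The series $[p^n](Z)/Z$ has constant term $p^n$, and its zeros are the nonzero $p^n$-torsion points. So Weierstrass preparation gives
\begin{equation}\label{torsum}
\sum_{0\neq u\in\FF[p^n]}v(u)=n.
\end{equation}
We also recall that $v(x-_\FF x')=v(x-x')$ for all points $x,x'$ of the disc.

\subsection{Germs at the boundary}

We continue to assume that $W$ is a separating line. Let $\EE^\dagger_C$ be the ring of Laurent series $f=\sum_{i\in\Z}a_iZ^i$ over $C$ which converge and are bounded on some annulus $0<v(Z)\leq s_0$. For such $f$ we put
$$
w_f(s)=\min_i\,(v(a_i)+is),\qquad\|f\|=\sup_i|a_i|=\lim_{s\to0}p^{-w_f(s)}.
$$
For rational $s$, the number $p^{-w_f(s)}$ is the maximum of $|f|$ on the circle $v(Z)=s$. If $f$ is a power series, $\|f\|$ is its supremum on the disc.

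Translation by a torsion point preserves the circles $v(Z)=s$ for small $s$. So does each element of $G_K$, since it is a semilinear automorphism of the disc fixing the origin. All these maps therefore act isometrically on $\EE^\dagger_C$.

\begin{defn}
The \emph{bounded Robba ring} of $\X_W$ is $\EE_K^\dagger(\X_W)=(\EE_C^\dagger)^{G_K}$.
\end{defn}

This is the ring of bounded functions, defined over $K$, on the complement of a large affinoid. For $\X$ it is the ring considered in \cite{BSX20}.

\section{Values at torsion points}

\subsection{A sampling theorem}

In this subsection $W$ is a separating line, and the field $K$ plays no role.

\begin{prop}\label{sampling}
Let $y$ be a point of the disc with $v(y)\leq s^*$, and put $S_n=\{x:[p^n]x=y\}$. Then for every $f\in\EE^\dagger_C$,
$$
\|f\|=\limsup_{n\to\infty}\ \max_{x\in S_n}|f(x)|.
$$
\end{prop}

\begin{proof}
By (\ref{newton}), the $Q^n$ points of $S_n$ lie on the circle of valuation $s_n=v(y)/Q^n$. Thus the right-hand side is at most $\|f\|$. Suppose it is strictly smaller. Then $f\neq0$, and there is a constant $c>0$ such that
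\begin{equation}\label{small}
v(f(x))\geq w_f(s_n)+c\qquad\text{for all large $n$ and all $x\in S_n$}.
\end{equation}

Let $m(s)$ be the number of zeros of $f$ on the circle $v(Z)=s$, counted with multiplicity. The function $w_f$ is concave and piecewise linear, and its slope drops by $m(s)$ at $s$. Fix $s_0$ in the interior of its domain, with $m(s_0)=0$. For $s<s_0$ we have
$$
w_f(s)=w_f(s_0)+w_f'(s_0)(s-s_0)-\sum_{s<s'<s_0}m(s')(s'-s).
$$
Since $w_f(s)$ is bounded below as $s\to0$, this gives the Blaschke condition
\begin{equation}\label{blaschke}
\sum_{0<s<s_0}m(s)\,s<\infty.
\end{equation}

We now bound $m(s_n)$ from below. On the circle $v(Z)=s_n$, the function $f$ is the product of a function of constant absolute value and the factors $Z-z$, where $z$ runs over the zeros of $f$ on this circle. Therefore, for $x\in S_n$,
$$
v(f(x))-w_f(s_n)=\sum_z\big(v(x-z)-s_n\big).
$$
All terms on the right lie in $[0,\infty]$. So (\ref{small}) implies
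\begin{equation}\label{perpoint}
c\leq\sum_z\min\{c,\ v(x-z)-s_n\}\qquad\text{for every }x\in S_n.
\end{equation}

Fix $z$, and let $x_0\in S_n$ be a point nearest to $z$. For every other $x\in S_n$ the ultrametric inequality gives
$$
v(x-z)\leq v(x-x_0)=v(x-_\FF x_0).
$$
As $x$ varies, $x-_\FF x_0$ runs over the nonzero points of $\FF[p^n]$. We bound the term of $x_0$ by $c$ and apply (\ref{torsum}) to the others. This yields
$$
\sum_{x\in S_n}\min\{c,\ v(x-z)-s_n\}\leq c+n.
$$
Summing (\ref{perpoint}) over $S_n$, we obtain $cQ^n\leq m(s_n)(c+n)$. In other words,
$$
m(s_n)\,s_n\geq\frac{c\,v(y)}{c+n}
$$
for all large $n$. The sum of the right-hand sides diverges, which contradicts (\ref{blaschke}).
\end{proof}

\begin{rem}\label{choosey}
Let $\zeta$ be a nonzero point of $\FF[p]$. The valuations of the $Q^j$ solutions of $[p^j]y=\zeta$ add up to $v(\zeta)$. So for large $j$ there is a solution with $v(y)\leq s^*$. For this $y$, the sets $S_n$ consist of torsion points. In particular, a bounded function which vanishes at all torsion points is zero.
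\end{rem}

\subsection{Traces in the cyclotomic tower}

For finite $K/\Q_p$ the next lemma is due to Tate \cite[Sect.~3.1]{Tat67}. We include the proof because we need it for all fields of finite conductor. The method is that of \cite[Sect.~2]{CG96}.

\begin{lem}\label{trace}
Suppose $k$ is fixed by $G^u$, where $u\geq1$ is an integer. Let $n\geq u$. Then $[K_{n+1}:K_n]=p$, and for all $x\in K_{n+1}$,
$$
v\Big(\frac1p\Tr_{K_{n+1}/K_n}(x)\Big)\geq v(x)-\varepsilon_n,\qquad\text{where }\varepsilon_n=(u+2)p^{u-n}.
$$
\end{lem}

\begin{proof}
For an integer $j\geq1$, the cyclotomic character maps $G^j$ onto $1+p^j\Z_p$. Choose $\sigma\in G^n$ with cyclotomic character $1+p^n$. It fixes $K_n$ and moves $\mu_{p^{n+1}}$. Thus $[K_{n+1}:K_n]=p$, and the trace is $1+\sigma+\cdots+\sigma^{p-1}$.

By continuity we may assume $x\in E_{n+1}$. Here $E/\Q_p$ is a finite Galois extension fixed by $G^u$, and $E_j=E(\mu_{p^j})$. Note that $\sigma$ also generates $\Gal(E_{n+1}/E_n)$.

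For a finite Galois extension $M/\Q_p$, let $h_M(w)$ be the order of the image of $G^w$ in $\Gal(M/\Q_p)$. By \cite[Ch.~IV, Prop.~4]{Ser79}, rewritten in the upper numbering, the different of $M$ satisfies
$$
v(\dd_M)=\int_{-1}^\infty\Big(1-\frac1{h_M(w)}\Big)\,dw.
$$
Let $j\geq u$. We compare $E_j$ with $F_j=\Q_p(\mu_{p^j})$, for which $v(\dd_{F_j})=j-\frac1{p-1}$. If $w\geq u$, then $G^w$ fixes $E$, so $h_{E_j}(w)=h_{F_j}(w)$. If $w\leq u$, then $h_{E_j}(w)\geq h_{F_j}(w)\geq p^{j-u}$. Consequently
$$
0\leq v(\dd_{E_j})-v(\dd_{F_j})\leq(u+1)p^{u-j}.
$$
Taking $j=n$ and $j=n+1$ shows that $v(\dd_{E_{n+1}/E_n})\geq1-(u+1)p^{u-n}$.

Finally, \cite[Ch.~III, Prop.~7]{Ser79} gives
$$
v(\Tr x)\geq v(x)+v(\dd_{E_{n+1}/E_n})-1/e_n,
$$
where $e_n\geq p^{n-1}$ is the absolute ramification index of $E_n$. The lemma follows.
\end{proof}

\section{Bounded functions}

In this section and the next, $K$ has finite conductor.

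\subsection{The operator $\psi$}

Let $W$ be a separating line. We return to multiplicative notation for characters. For $f\in\EE_C^\dagger$, the average of $f$ over $\widehat T[p]$ descends along the covering $[p]$. By (\ref{newton}) there is thus a unique $\psi(f)\in\EE_C^\dagger$ such that
\begin{equation}\label{psi}
\psi(f)(\chi^p)=p^{-d}\sum_{\zeta\in\widehat T[p]}f(\chi\zeta).
\end{equation}
Its norm equals the norm of the right-hand side. The operator $\psi$ commutes with $G_K$, and it preserves the functions defined on the whole disc. For such a function,
\begin{equation}\label{psin}
\psi^n(f)(1)=p^{-nd}\sum_{\chi\in\widehat T[p^n]}f(\chi).
\end{equation}

The following is the key step of the paper.

\begin{prop}\label{contraction}
We have $\|\psi(f)\|\leq\|f\|$ for all $f\in\EE_K^\dagger(\X_W)$.
\end{prop}

\begin{proof}
For a character $\zeta$ of order $p$, define
$$
(e_\zeta f)(\chi)=\frac1p\sum_{i=0}^{p-1}f(\chi\zeta^i).
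$$
The subgroup generated by $\zeta$ is stable under $G_K$. So $e_\zeta$ preserves $\EE^\dagger_K(\X_W)$. If $\zeta_1,\ldots,\zeta_d$ is a basis of $\widehat T[p]$, then the right-hand side of (\ref{psi}) is $e_{\zeta_1}\cdots e_{\zeta_d}f$. It is therefore enough to prove $\|e_\zeta f\|\leq\|f\|$.

Choose $j$ and $y$ as in Remark \ref{choosey}, and let $\chi\in S_n$ with $n$ large. Put $N=n+j$, so that $\chi^{p^N}=\zeta$. The character $\chi$ has order $p^{N+1}$, and hence $f(\chi)\in K_{N+1}$. By Lemma \ref{trace}, the conjugates of $\chi$ under $\Gal(K_{N+1}/K_N)$ are the $p$ characters
$$
\chi^{1+ip^N}=\chi\zeta^i,\qquad0\leq i<p.
$$
Since $f$ is $G_K$-invariant, we conclude that
$$
(e_\zeta f)(\chi)=\frac1p\Tr_{K_{N+1}/K_N}f(\chi).
$$
Lemma \ref{trace} now gives
$$
\max_{S_n}|e_\zeta f|\leq p^{\varepsilon_N}\max_{S_n}|f|.
$$
Let $n\to\infty$, so that $\varepsilon_N\to0$. Proposition \ref{sampling}, applied to $e_\zeta f$ and to $f$, yields $\|e_\zeta f\|\leq\|f\|$.
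\end{proof}

\subsection{Recovering the measure}

The next theorem contains part (1) of Theorem \ref{mainone}.

\begin{thm}\label{general}
Suppose $K$ has finite conductor, and let $W\subset\Hom_{\Z_p}(T,K)$ be a separating subspace of any dimension. Then the Fourier transform is an isomorphism
$$
\OO_K[\![T]\!]\iso\OO^+(\X_W).
$$
\end{thm}

\begin{proof}
Injectivity was noted after (\ref{inversion}). Let $f\in\OO^+(\X_W)$, and define
\begin{equation}\label{defmu}
\mu(a+p^nT)=p^{-nd}\sum_{\chi\in\widehat T[p^n]}\chi(a)^{-1}f(\chi).
\end{equation}
The sum is $G_K$-invariant, so it lies in $K$. By orthogonality of characters, $\mu$ is finitely additive, and $\int\chi\,d\mu=f(\chi)$ for all torsion characters $\chi$. We must show that $\mu$ takes values in $\OO_K$ and that $\hat\mu=f$.

First assume $\dim W=1$. By (\ref{psin}), the number (\ref{defmu}) is the value at $1$ of $\psi^n(\hat\delta_{-a}f)$. The function $\hat\delta_{-a}f$ lies in $\OO^+(\X_W)$. By Proposition \ref{contraction}, so does its image under $\psi^n$. Hence $\mu\in\OO_K[\![T]\!]$. The bounded function $f-\hat\mu$ vanishes at all torsion points, so it is zero by Remark \ref{choosey}.

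In general, let $w_1,\ldots,w_m$ be a basis of $W$. By Lemma \ref{trace} we can choose $K'=K_j$ of degree at least $m$ over $K$. Pick $\alpha_1,\ldots,\alpha_m\in K'$ linearly independent over $K$. For $g\in\GL(W)$ put
$$
w_g=\sum_i\alpha_i\,g(w_i)\in W\otimes_KK'.
$$
If $w_g(a)=0$, then $g(w_i)(a)=0$ for all $i$, and so $a=0$. Thus $K'w_g$ is a separating line. Its character variety is a curve in $\X_{W,K'}$ which contains all torsion points. Apply the first case, over $K'$, to the restriction of $f$ to this curve. The measure (\ref{defmu}) does not depend on $g$. We find that it takes values in $K\cap\OO_{K'}=\OO_K$, and that $f-\hat\mu$ vanishes on each of these curves.

Fix a torsion character $\chi$. The function $w\mapsto(f-\hat\mu)(\chi\exp w)$ is analytic near the origin of $W\otimes_KC$, and it vanishes along every line $Cw_g$. Hence each homogeneous part of its Taylor series vanishes at all the $w_g$. These points are Zariski dense in $W\otimes_KC$, because $\GL_m(K)$ is Zariski dense in $\GL_m(C)$. So $f-\hat\mu$ vanishes near $\chi$. Lemma \ref{identity} gives $f=\hat\mu$.
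\end{proof}

\begin{rem}
Let $\rho$ be a continuous representation of a profinite group, for example a Galois group, with values in $\GL_n(\OO(\X_W))$. At each point of $\X_W$ the eigenvalues of $\rho$ are integral. By Theorem \ref{general}, its characteristic polynomials have coefficients in $\OO_K[\![T]\!]$. They therefore extend uniquely, as bounded functions, to the whole polydisc $\widehat T_K$.
\end{rem}

\section{A Hartogs theorem}

\subsection{Vanishing of residues}

Let $W$ be a separating line. For a differential $\eta=\sum a_iZ^i\,dZ$ on a circle, put $\res(\eta)=a_{-1}$. Suppose $\phi(Z)=cZ^m(1+h(Z))$ maps another circle into this one, and $|h|<1$ there. Then
\begin{equation}\label{respull}
\res(\phi^*\eta)=m\res(\eta).
\end{equation}
By continuity it is enough to check this for $\eta=Z^i\,dZ$. If $i\neq-1$, both differentials are exact. If $i=-1$, then $\phi^*\eta=m\,dZ/Z+d\log(1+h)$.

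Near the boundary, (\ref{respull}) applies to translation by a torsion point with $m=1$, and to $[p]$ with $m=p^d$.

The next theorem contains Theorem \ref{maintwo}.

\begin{thm}\label{hartogs}
Suppose $K$ has finite conductor, $W$ is a separating line, and $d\geq2$. Then $\EE_K^\dagger(\X_W)=\OO_K[\![T]\!][1/p]$. The elements of norm at most $1$ form the subring $\OO_K[\![T]\!]$.
\end{thm}

\begin{proof}
Let $\eta_0=u(Z)\,dZ$ be an invariant differential of $\FF$, with $u\in\OO_C[\![Z]\!]^\times$. Then $[p]^*\eta_0=p\eta_0$, and $|\res(f\eta_0)|\leq\|f\|$ for all $f\in\EE^\dagger_C$. Averaging over translations and using (\ref{respull}), we get
$$
\res(f\eta_0)=\res\big((\psi(f)\circ[p])\,\eta_0\big)=p^{-1}\res\big([p]^*(\psi(f)\eta_0)\big)=p^{d-1}\res(\psi(f)\eta_0).
$$
Now let $f\in\EE^\dagger_K(\X_W)$. Iterating this identity and using Proposition \ref{contraction} gives
$$
|\res(f\eta_0)|\leq p^{-n(d-1)}\|f\|\qquad\text{for all }n.
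$$
As $d\geq2$, it follows that $\res(f\eta_0)=0$.

The same applies to $\hat\delta_af$ for every $a\in T$. So the continuous linear form $h\mapsto\res(hf\eta_0)$ on $\OO(\X_{W,C})$ kills all the $\hat\delta_a$. Their span is dense. Indeed, it is dense in $\OO(\widehat T_C)$, which surjects onto $\OO(\X_{W,C})$ because $\X_{W,C}$ is a closed subvariety of a Stein space. Hence the linear form is zero.

Taking $h=Z^i/u(Z)$ with $i\geq0$ shows that the coefficient of $Z^{-i-1}$ in $f$ vanishes. So $f$ is a $G_K$-invariant function on the whole disc, with supremum $\|f\|$. We conclude by Theorem \ref{general}.
\end{proof}

\subsection{Divisors and $(\varphi,\Gamma)$-modules}

In this subsection $L\neq\Q_p$ and $K/L$ is finite. Schneider and Teitelbaum showed in \cite[Sect.~3]{ST01} that the ideal of the identity in $\OO(\X)$ is not principal. In fact there are no relations at all among the classes of points.

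\begin{cor}
The free abelian group on the closed points of $\X$ injects into $\Pic(\X)$.
\end{cor}

\begin{proof}
Let $f$ be a nonzero meromorphic function on $\X$ with finitely many zeros and poles. Over $C$, it is a rational function of $Z$ times a function without zeros on the disc. The second factor has constant absolute value. So $f$ and $1/f$ both lie in $\EE^\dagger_K(\X)$. By Theorem \ref{hartogs}, both are holomorphic on $\X$. Hence the divisor of $f$ is zero.
\end{proof}

Fix a uniformizer $\pi$ of $L$. Multiplication on $\OO_L$ by $\pi$, and by the elements of $\Gamma=\OO_L^\times$, induces an endomorphism $\varphi$ and an action of $\Gamma$ on $\EE^\dagger_K(\X)$. Let $\Lambda$ be the ring of elements of norm at most $1$ in $\EE^\dagger_K(\X)$, or in its completion. By Theorem \ref{hartogs}, both rings equal $\OO_K[\![\OO_L]\!]$.

\begin{cor}\label{phigamma}
Let $M$ be a finite free $\Lambda$-module with commuting semilinear actions of $\varphi$ and $\Gamma$. Assume that $\varphi(M)$ generates $M$. Then $M\simeq\Lambda\otimes_{\OO_K}M_0$, where $M_0$ is a representation of $L^\times$ on a finite free $\OO_K$-module.
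\end{cor}

\begin{proof}
This is Dwork's trick. Let $I\subset\Lambda$ be the augmentation ideal, and put $M_0=M/IM$. Then $\varphi$ is bijective on $M_0$. The ideals generated by $\varphi^n(I)$ tend to $0$ in the topology of the maximal ideal, because $\delta_{p^na}-1\in\mm_\Lambda^{n+1}$.

Given $x\in M_0$, choose lifts $x_n\in M$ of $\varphi^{-n}(x)$. The sequence $\varphi^n(x_n)$ converges, and its limit does not depend on the choices. This defines the unique $\OO_K$-linear section $M_0\to M$ that commutes with $\varphi$. By uniqueness, it also commutes with $\Gamma$. Nakayama's lemma shows that $\Lambda\otimes_{\OO_K}M_0\to M$ is an isomorphism.
\end{proof}

In particular, $M[1/p]$ is never absolutely irreducible of rank greater than one.

\section{Perfectoid coefficient fields}

Here we prove part (2) of Theorem \ref{mainone}. So $K$ is perfectoid and $L\neq\Q_p$. We use the notation of Example \ref{LT}.

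The input is the almost vanishing of Galois cohomology: the continuous cohomology group $H^1(G_K,\OO_C)$ is killed by $\mm_K$. See \cite[Sect.~3.2]{Tat67} for the method and \cite[Lem.~4.10]{Sch13} for the general statement. Since $|K^\times|$ is dense in $\mathbb{R}_{>0}$, the same holds for $H^1(G_K,c\,\OO_C)$ for every $c\in C^\times$.

\begin{lem}\label{exotic}
There is an $f\in\OO(\X)$ with $\|f\|<1$ and $f\equiv t\pmod{t^2}$.
\end{lem}

\begin{proof}
Put $M_n=\OO_C[\![Z]\!]/(Z^n)\subset C[\![t]\!]/(t^n)$. Since $Z\equiv t/\Omega\pmod{t^2}$, we have exact sequences of continuous $G_K$-modules
$$
0\longrightarrow\Omega^{-n}\OO_C\cdot t^n\longrightarrow M_{n+1}\longrightarrow M_n\longrightarrow0.
$$
They split as sequences of $\OO_C$-modules. So the cokernel of $M_{n+1}^{G_K}\to M_n^{G_K}$ is killed by $\mm_K$.

As $|\Omega|<1$, we can choose $c_1\in K$ with $|c_1\Omega|\leq1$, and $c_n\in\mm_K$ for $n\geq2$, such that
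$$
P=\prod_{n\geq1}|c_n|>1.
$$
Start with $f_2=c_1t\in M_2^{G_K}$. Inductively, let $f_{n+1}\in M_{n+1}^{G_K}$ be a lift of $c_nf_n$. The elements $f_n/(c_1\cdots c_{n-1})$ are compatible, and they define a series $f\in K[\![t]\!]$ with $f\equiv t\pmod{t^2}$. Its coefficients as a series in $Z$ have absolute value at most $P^{-1}$. Now use (\ref{intersection}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainone}(2)]
Suppose (\ref{fourier}) becomes surjective after inverting $p$. It is then a continuous bijection between Banach spaces, and hence a homeomorphism. Write the function of Lemma \ref{exotic} as $f=\hat\mu$. The coefficient of $t$ in $\hat\mu$ is $\int_{\OO_L}x\,d\mu$. It equals $1$, so $\|\mu\|\geq1$. The norm on measures is multiplicative, and therefore $\|\mu^n\|\geq1$ for all $n$. But $f^n\to0$, a contradiction.
\end{proof}

\section{Moments and base change}\label{appl}

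From now on $K$ has finite conductor and contains $L$. We keep the notation of Example \ref{LT}.

\subsection{The moment problem}

Let $r\geq1$, and put $t_i=\Omega\log_\FF Z_i$ for $1\leq i\leq r$. For $\alpha\in\N_0^r$ we write $t^\alpha=\prod t_i^{\alpha_i}$ and $\alpha!=\prod\alpha_i!$.

\begin{cor}\label{moments}
Let $(m_\alpha)_{\alpha\in\N_0^r}$ be a family of elements of $K$. There is an $\OO_K$-valued measure $\mu$ on $\OO_L^r$ with $\int x^\alpha\,d\mu=m_\alpha$ for all $\alpha$ if and only if
$$
\sum_\alpha m_\alpha\frac{t^\alpha}{\alpha!}\in\OO_C[\![Z_1,\ldots,Z_r]\!].
$$
The measure is then unique.
\end{cor}

\begin{proof}
Take $T=\OO_L^r$, and let $W$ be spanned by the $r$ coordinate functions. Then $W$ is separating and $\X_W=\X^r$. As in (\ref{intersection}),
$$
\OO^+(\X^r)=\OO_C[\![Z_1,\ldots,Z_r]\!]\cap K[\![t_1,\ldots,t_r]\!].
$$
The Taylor series of $\hat\delta_a$ at the identity is $\exp(\sum a_it_i)$. So that of $\hat\mu$ is $\sum_\alpha(\int x^\alpha\,d\mu)\,t^\alpha/\alpha!$. The result is now Theorem \ref{general}.
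\end{proof}

\subsection{Base change for saturated groups}

Assume $K/\Q_p$ is finite. Let $G$ be a saturated $p$-valued group of rank $r$, with a chosen ordered basis. In \cite[Sect.~5]{LSS26} one finds a dagger group $\mathbb{G}$ over $\Q_p$ with $\mathbb{G}(\Q_p)=G$. Its underlying space is the closed unit polydisc, with coordinates $x_1,\ldots,x_r$. The algebra $D^\dagger(G,K)$ is the dual of the space $\mathcal{C}^\dagger(G,K)$ of functions on $\mathbb{G}_K$.

The group $G_L=\mathbb{G}(L)$ is compact and $L$-analytic, with underlying manifold $\OO_L^r$. Every $f\in\mathcal{C}^\dagger(G,K)$ can be evaluated on $G_L$, so we obtain a map
$$
b:\OO_K[\![G_L]\!]\longrightarrow D^\dagger(G,K),\qquad b(\mu)(f)=\int_{G_L}f\,d\mu.
$$
It is a ring homomorphism, because the comultiplication of $\mathbb{G}$ induces the group law of $G_L$. This is base change in the spirit of \cite{Clo17}, restricted to the Iwasawa algebra.

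\begin{cor}
The map $b$ is injective. A distribution $\lambda\in D^\dagger(G,K)$ lies in its image if and only if
$$
\sum_\alpha\lambda(x^\alpha)\frac{t^\alpha}{\alpha!}\in\OO_C[\![Z_1,\ldots,Z_r]\!].
$$
\end{cor}

\begin{proof}
The polynomials are dense in $\mathcal{C}^\dagger(G,K)$. So $b(\mu)=\lambda$ holds exactly when the moments of $\mu$ are the numbers $\lambda(x^\alpha)$. Apply Corollary \ref{moments}.
\end{proof}

\subsection{Integer-valued polynomials}

Let $\Int\subset L[x]$ be the ring of polynomials that map $\OO_L$ into itself. Define $c_{i,j}\in\Int$ by
$$
[x](Z)^i=\sum_{j\geq0}c_{i,j}(x)Z^j,
$$
where $[x](Z)=\exp_\FF(x\log_\FF Z)$. Let $\Pol\subset\Int$ be the $\OO_L$-span of all the $c_{i,j}$.

De Shalit and Iceland \cite{dSI09} proved that the $c_{1,j}$ generate $\Int$ as an algebra. The stronger equality $\Pol=\Int$ is discussed in \cite{AB23,BS25}. The observation that it would follow from the surjectivity of (\ref{fourier}) is due to Ardakov and Berger. We give the short argument.

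\begin{cor}
For every finite extension $L/\Q_p$ we have $\Pol=\Int$.
\end{cor}

\begin{proof}
The module $\Pol$ contains $c_{j,j}=x^j$. Its elements of degree at most $n$ form a finitely generated module, which is a direct summand of the corresponding module for $n+1$. So $\Pol$ has an $\OO_L$-basis, and this is also an $L$-basis of $L[x]$. It suffices to show that each coordinate form $\ell:L[x]\to L$ of this basis maps $\Int$ into $\OO_L$.

Write $\Theta(Z)=\sum_i\theta_iZ^i$, with $\theta_i\in\OO_C$. We have the identity of formal series
$$
\sum_n x^n\frac{t^n}{n!}=\Theta([x](Z))=\sum_j\Big(\sum_{i\leq j}\theta_ic_{i,j}(x)\Big)Z^j.
$$
Apply $\ell$ to each coefficient. Since $\ell(\Pol)\subset\OO_L$, we find that $\sum_n\ell(x^n)t^n/n!$ lies in $\OO_C[\![Z]\!]$. By Corollary \ref{moments} with $K=L$, the form $\ell$ is integration against an $\OO_L$-valued measure on $\OO_L$. Hence $\ell(\Int)\subset\OO_L$.
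\end{proof}

\end{document}
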